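\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Hh}{\mathcal H}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{\bf A concentration inequality\\ and a converse to Young's theorem\\ for area-preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a $C^\infty$ area-preserving diffeomorphism of a closed surface with exponential decay of correlations, we prove a Gaussian concentration inequality for all componentwise Lipschitz observables of $n$ variables. No hyperbolicity is assumed. The inequality comes from a converse to Young's theorem: every such map is modelled by a Young tower with exponential tails. The main step is to show that deep tangencies between stable and unstable directions occupy exponentially small area. We give applications to the empirical measure, to shadowing and to the angle between the Oseledets directions.

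\bigskip
\noindent{\bf key-words}: Gaussian concentration, decay of correlations, Young tower, Pesin block, tangency, empirical measure, shadowing.
\end{abstract}

\tableofcontents

\section{Introduction}

A function of many independent variables that is not too sensitive to any one of them stays close to its mean. Concentration inequalities quantify this for every sample size, and they require no formula for the function \cite{Le,Mc}. This makes them useful in dynamics, where many quantities computed from an orbit segment $x,Tx,\dots,T^{n-1}x$ are not Birkhoff sums.

Something must then replace independence. Collet, Mart\'inez and Schmitt \cite{CMS} proved a Gaussian bound for uniformly expanding interval maps. A variance bound followed for Young towers with exponential tails \cite{CCS}. Chazottes, Collet, Redig and Verbitskiy \cite{CCRV} obtained one for maps with an indifferent fixed point, by combining decay of correlations with distortion estimates for these maps. Chazottes and Gou\"ezel \cite{CG} then found the optimal inequalities for Young towers with exponential or polynomial tails. All these results start from a known expanding or Markov structure.

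One would like to know whether decay of correlations is enough by itself. This is tied to the converse of Young's theorem \cite{Y}, according to which a tower with exponential tails gives exponential mixing. Converse results are known when the expanding directions are given in advance, namely for nonuniformly expanding maps \cite{AFLV} and for partially hyperbolic systems \cite{AM,AMM}. For a general diffeomorphism, exponential mixing of a smooth measure implies the Bernoulli property \cite{DKR} and, by work of Castro described in \cite{MO}, the central limit theorem. Quantitative control of Pesin sets has remained a separate hypothesis; it is the assumption of Maldonado and O'Hare \cite{MO}. On surfaces, hyperbolic measures always lift to towers \cite{Sa1,CLP}, but these constructions say nothing about the tails. Buzzi, Crovisier and Sarig \cite{BCS2} obtained exponential tails for measures of maximal entropy.

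In this paper we settle both questions for $C^\infty$ diffeomorphisms of closed surfaces preserving an area form. Exponential mixing alone implies Gaussian concentration (Theorem \ref{gauss}), and for a mixing map it is equivalent to the existence of a tower with exponential tails (Theorem \ref{tower}).

The obstacle is the presence of tangencies, that is, of vectors contracted for a long time both in the future and in the past. After a tangency, the future itinerary is for a while a function of the past one. An observable of many variables can detect this loss of randomness, whereas pair correlations have no evident reason to. We suppose that deep tangencies occupy a set whose area is not exponentially small, and we zoom into this set. In the limit, the fine oscillations of the stable direction in the future must cancel those of the unstable direction in the past. Mixing makes these two pieces of information independent, so the oscillations are trivial. The stable direction is then continuous along unstable manifolds, which in turn excludes the tangencies. Tangencies nested inside one another are treated by an induction on the ratio of duration to depth.

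Several tools are borrowed. The zooming follows Furstenberg \cite{Fu} and Hochman and Shmerkin \cite{HS}. The control of iterated curves adapts Yomdin's idea \cite{Yo}, used on surfaces in \cite{BCS1,Bu}. Our measure of oscillation is a relative of the Anosov cocycle \cite{HK} and of the templates of \cite{TZ}. Lemmas \ref{growth} and \ref{curve} are finite-time versions of arguments in \cite{DKR}. Once the geometric estimates are proved, the tower is obtained from the coding of \cite{Sa1,BCS2} and the inequality from \cite{CG}.

Section \ref{defs} describes the maps and the known results we use. Section \ref{main} states the theorems and Section \ref{appl} gives applications. The proofs are in Section \ref{proof}, except for two distortion lemmas left to the appendix.

\section{The maps and their properties}\label{defs}

\subsection{The map and the decay of correlations}

Let $M$ be a compact connected surface without boundary, $\omega$ a smooth area form of total mass one, and $\mu$ the corresponding measure. We fix a Riemannian metric with area form $\omega$, and an isometric embedding of $M$ in some $\R^d$ in which $C^r$ norms are computed. Throughout, $T$ is a $C^\infty$ diffeomorphism of $M$ with $T^*\omega=\omega$. Logarithms are in base two, and $\Lambda\ge1$ is an integer with $\|DT^{\pm1}\|\le2^\Lambda$.

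We say that $T$ is \emph{exponentially mixing} if there are $C,\eta>0$ such that, for all Lipschitz $v,w$ and $n\ge0$,
\begin{equation}\label{em}
\Big|\int v\circ T^n\,w\,d\mu-\int v\,d\mu\int w\,d\mu\Big|\le C2^{-\eta n}\|v\|_{\lip}\|w\|_{\lip}.
\end{equation}
By mollification, H\"older or $C^r$ norms give the same notion. The condition is unchanged if $T$ is replaced by $T^{-1}$. Writing $A^\rho$ for the $\rho$-neighbourhood of a set $A$, it gives
\begin{equation}\label{sets}
\mu(A\cap T^{-n}B)\le\mu(A^\rho)\mu(B^\rho)+C\rho^{-2}2^{-\eta n},\qquad 0<\rho\le1.
\end{equation}

\subsection{Stable and unstable manifolds}

We call a point \emph{regular} if it is Lyapunov regular with nonzero exponents. It then has directions $E^s,E^u$ and manifolds $W^s,W^u$. As in \cite{BCS2}, a \emph{$(\chi,\eps)$-Pesin block} is a set $P$ with an invariant splitting along its orbits such that, for some $C$ and all $x\in P$, $n\in\Z$, $k\ge0$,
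\[
\max\big(\|DT^k|_{E^s(T^nx)}\|,\ \|DT^{-k}|_{E^u(T^nx)}\|\big)\le C2^{-\chi k+\eps|n|}.
\]
We use the following facts, and their analogues for $T^{-1}$.

\medskip\noindent{\bf Absolute continuity} \cite{Pe}, \cite[Chapter 8]{BP}. The regular points are covered by countably many compact Pesin blocks on which local stable manifolds vary continuously in the $C^1$ topology. On such a block, the holonomy between two transversal curves is absolutely continuous, and its Jacobian tends to $1$ when one curve tends smoothly to the other. The local stable manifolds through a positive-length subset of a transversal fill a set of positive area. A measurable subset of their union has zero area if it meets each of them in zero length. If $\mu$-almost every point is regular, then so is almost every point of $W^s(y)$, for $\mu$-almost every $y$.

\medskip\noindent{\bf Affine parametrizations} \cite{KK,KS}. Suppose that $\mu$ is ergodic with nonzero exponents. For almost every $y$ and every nonzero $u\in E^u(y)$, there is a $C^\infty$ diffeomorphism $\varphi_u:\R\to W^u(y)$, measurable in $u$, with
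\[
\varphi_u(0)=y,\quad\varphi_u'(0)=u,\quad\varphi_{\lambda u}(s)=\varphi_u(\lambda s),\quad T\circ\varphi_u=\varphi_{DTu}.
\]

\subsection{Towers and coding}\label{coding}

We use the towers of \cite[Section 3]{CG}, without requiring aperiodicity. A \emph{Young tower} is a probability-preserving system partitioned into sets $\Delta_{\alpha,\ell}$, $0\le\ell<R_\alpha$. The dynamics maps each $\Delta_{\alpha,\ell}$ bijectively onto the next one, and the last one onto the base $\bigcup_\alpha\Delta_{\alpha,0}$. The logarithm of the Jacobian is uniformly Lipschitz on these sets for the metric $\vartheta^{s(x,y)}$, where $\vartheta<1$ and $s$ is the separation time. The tails are \emph{exponential} if $R$ has an exponential moment on the base. We say that $T$ is \emph{modelled} by the tower if $(M,T,\mu)$ is a factor of its natural extension, through a map that is Lipschitz for the two-sided separation metric.

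\medskip\noindent{\bf Coding.} Suppose that $\mu$ is ergodic with nonzero exponents, and let $\chi>0$. There are $\eps>0$, an irreducible countable Markov shift $\Sigma$ with a fully supported invariant probability $\hat\mu$, and a H\"older factor map $\pi:(\Sigma,\hat\mu)\to(M,\mu)$, with two properties.
\begin{itemize}
\item[(a)] The logarithm of the Jacobian of the one-sided version of $\hat\mu$ is uniformly H\"older on cylinders of length two.
\item[(b)] For each $(\chi,\eps)$-Pesin block $P$ there is a finite set of symbols containing the zeroth coordinate of $\hat\mu$-almost every point of $\pi^{-1}P$.
\end{itemize}
This is Sarig's coding \cite{Sa1}. Property (a) holds because $\hat\mu$ is an equilibrium measure for the lifted geometric potential \cite{Sa2,BS}. Property (b) is the bornological property of \cite[Section 10]{BCS2}.

\section{Concentration inequality}\label{main}

A function $K:M^n\to\R$ is \emph{componentwise Lipschitz} if it is Lipschitz in each variable, uniformly in the others. Let $\lip_j(K)$ be the best constant for the $j$-th variable, and write $K_T(x)=K(x,Tx,\dots,T^{n-1}x)$.

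\begin{theorem}\label{gauss}
Let $T$ be a $C^\infty$ diffeomorphism of a closed surface that preserves an area form and is exponentially mixing. There is $C_*>0$ such that, for all $n$ and all componentwise Lipschitz $K:M^n\to\R$,
\[
\int\exp\Big(K_T-\int K_T\,d\mu\Big)\,d\mu\le\exp\Big(C_*\sum_{j=1}^n\lip_j(K)^2\Big).
\]
\end{theorem}

Expanding to second order, and applying Markov's inequality to multiples of $K$, we get the following bounds.

\begin{corollary}\label{cor}
Put $V=\sum_j\lip_j(K)^2$. The variance of $K_T$ is at most $2C_*V$, and for all $t>0$
\[
\mu\Big(K_T-\int K_T\,d\mu\ge t\Big)\le e^{-t^2/(4C_*V)}.
\]
\end{corollary}

Theorem \ref{gauss} will be deduced from the following description of exponential mixing.

\begin{theorem}\label{tower}
Let $T$ be a $C^\infty$ diffeomorphism of a closed surface that preserves an area form, and suppose that $\mu$ is mixing. The following are equivalent.
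\begin{itemize}
\item[(i)] $T$ is exponentially mixing.
\item[(ii)] There is $\chi>0$ such that, for every $\eps>0$, some $(\chi,\eps)$-Pesin block $P$ and constants $C,c>0$ satisfy
\[
\mu\big(x:\ \#\{0\le i<n:T^ix\in P\}<n/2\big)\le C2^{-cn}\qquad(n\ge1).
\]
\item[(iii)] $T$ is modelled by a Young tower with exponential tails.
\end{itemize}
\end{theorem}

\begin{remark}
The new implication is (i)$\Rightarrow$(ii). Its proof uses dimension two and infinite smoothness. It proceeds by contradiction, so it gives no value for $C_*$.
\end{remark}

\section{Some applications}\label{appl}

In this section $T$ is as in Theorem \ref{gauss}. The first two observables were studied under structural assumptions in \cite{CMS,CCRV,CG}.

\subsection{Empirical measure}

Let $\mathcal D_n(x)$ be the Kantorovich distance between $\frac1n\sum_{j<n}\delta_{T^jx}$ and $\mu$. It comes from a function with $\lip_j\le1/n$, so Corollary \ref{cor} applies.

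\begin{theorem}
For all $n\ge1$ and $t>0$,
\[
\mu\Big(\Big|\mathcal D_n-\int\mathcal D_n\,d\mu\Big|\ge\frac t{\sqrt n}\Big)\le2e^{-t^2/(4C_*)}.
\]
\end{theorem}

\subsection{Shadowing}

For a set $A$ of positive area, let $\mathcal Z_A(x)=\frac1n\inf_{y\in A}\sum_{j<n}d(T^jx,T^jy)$.

\begin{theorem}
For all $n\ge1$ and $t>0$,
\[
\mu\Big(\mathcal Z_A\ge\frac{t+2\sqrt{C_*|\ln\mu(A)|}}{\sqrt n}\Big)\le e^{-t^2/(4C_*)}.
\]
\end{theorem}

Again $\lip_j\le1/n$. Since $\mathcal Z_A$ vanishes on $A$, Corollary \ref{cor} for $-\mathcal Z_A$ bounds its mean by $2\sqrt{C_*|\ln\mu(A)|/n}$. The same corollary for $\mathcal Z_A$ gives the theorem.

\subsection{Angle between the Oseledets directions}

\begin{theorem}
There are $C,c>0$ such that $\mu(\angle(E^s,E^u)\le\rho)\le C\rho^c$ for all $\rho>0$.
\end{theorem}

Indeed, by Lemma \ref{slow} below, outside a set of area $C2^{-cn}$ we have $\|DT^i|_{E^u}\|\ge2^{\chi i}$ for all $i\ge n$. Formula \eqref{kappa} then bounds the cotangent of the angle by $Cn4^{\Lambda n}$.

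\section{Proof of Theorems \ref{gauss} and \ref{tower}}\label{proof}

We assume \eqref{em} until Subsection \ref{end}.

\subsection{Growth of vectors and tangencies}

For a nonzero vector $u$ at $x$, write $u_n=DT^nu$ and $b(n)=\log|u_n|$. The \emph{drop} of $u$ on a time interval is the maximum of $b(i)-b(i')$ over $i\le i'$ in this interval.

Let $u^*$ be the vector orthogonal to $u$ with $\omega(u,u^*)=1$, so that $|u^*|=1/|u|$. Since $T$ preserves $\omega$, we have $DTu^*=u_1^*-a(u)u_1$, where $a$ is smooth on nonzero vectors and $a(\lambda u)=\lambda^{-2}a(u)$. Hence, for $n\le n'$ and $\kappa\in\R$,
\begin{equation}\label{frame}
DT^{n'-n}(u_n^*+\kappa u_n)=u_{n'}^*+\Big(\kappa-\sum_{n\le i<n'}a(u_i)\Big)u_{n'}.
\end{equation}
In particular, if the drop on $[0,n]$ is at most $D$, then
\begin{equation}\label{norm}
\|D_{T^ix}T^{i'-i}\|\le Cn4^D\,2^{b(i')-b(i)},\qquad0\le i\le i'\le n.
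\end{equation}

\begin{lemma}\label{growth}
There are $\chi,C>0$ such that every nonzero vector with drop $D$ on $[0,n]$ satisfies $b(n)-b(0)+4D\ge2\chi n-C$.
\end{lemma}

\begin{proof}
Let $Q$ be the largest of the norms in \eqref{norm}, so $Q\le Cn2^{b(n)-b(0)+4D}$. Put $\rho=c/(nQ^2)$ with $c$ small. In exponential charts along the orbit, $T$ is its derivative plus a quadratic error. By induction, $T^i$ maps the ball $A$ of radius $\rho$ about $x$ into the ball of radius $Q\rho+CnQ(2Q\rho)^2\le2Q\rho$ about $T^ix$, for $i\le n$. So $T^nA$ lies in a ball $B$ of radius $2c$. For small $c$ we have $\mu(A^\rho)\mu(B^\rho)\le\mu(A)/2$, and \eqref{sets} gives $\rho^4\le C2^{-\eta n}$. The lemma follows with $\chi=\eta/20$.
\end{proof}

It follows that the positive Lyapunov exponent of $\mu$ is at least $2\chi$. Thus almost every point is regular.

Let $\Hh(m,\tau)$ be the set of points carrying a unit vector $w$ such that
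\[
|DT^{n^+}w|\le2^{-m},\qquad|DT^{-n^-}w|\le2^{-m}
\]
for some $n^\pm\ge0$ with $n^++n^-\le\tau m$. These are the tangencies of depth $m$ and duration at most $\tau m$. The next three subsections prove the following estimate.

\begin{theorem}\label{tang}
For every $\tau>0$, $\mu(\Hh(m,\tau))$ decays exponentially in $m$.
\end{theorem}

\subsection{Zooming into a thick set}

Fix finitely many \emph{squares}, that is, smooth embeddings $\Gamma:[0,1]^2\to M$ with $|\partial_1\Gamma|\le1$. Choose them so that, for every point and every direction there, some square contains the point and has $\partial_1\Gamma$ at an angle at least $1/C$ from this direction. For $x$ in a given square, $u$ and $b$ refer to the horizontal vector $\partial_1\Gamma$ at $x$. Let
\[
p_\ell(x)=\min\{n\ge0:\ b(n)\ge\ell\}
\]
be the first passage time at \emph{level} $\ell$.

A \emph{thick sequence} consists of Borel subsets $G_m$ of one square, defined for infinitely many $m$, such that
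\[
\mu(G_m)\ge2^{-o(m)},\qquad p_m\le Lm\ \text{ on }G_m,
\]
for a constant $L$. It is \emph{two-sided} if it is also thick for $T^{-1}$; superscripts $\pm$ then refer to $T^{\pm1}$. We choose $x\in G_m$ uniformly in the coordinates of the square and, independently, a uniform $j\in\{1,\dots,m\}$. Probabilities and tightness refer to this choice, as $m\to\infty$.

Let $J_j$ be the horizontal dyadic segment of generation $j$ containing $x$. Let $\iota_j:[0,1]\to J_j$ be its parametrization, affine in coordinates, and define $U_j$ by $x=\iota_j(U_j)$. Put
\[
n_j=\min\{n\ge0:\max|(T^n\iota_j)'|\ge1\},\qquad\sigma_j=T^{n_j}\iota_j,
\]
and $y_j=\sigma_j(U_j)$, $v_j=\sigma_j'(U_j)=2^{-j}u_{n_j}$. The time $n_j$ and the curve $\sigma_j$ depend only on $J_j$. The times are nondecreasing, with $j/\Lambda\le n_j\le p_j$, and $1\le\max|\sigma_j'|\le2^\Lambda$. In the two-sided case, let
\[
N_j(s)=D_{\sigma_j^-(s)}T^{\,n_j^++n_j^-},
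\]
regarded as a $d\times d$ matrix vanishing on normal vectors. Lemma \ref{yomdin} in the appendix shows that, for every $r$,
\begin{equation}\label{tight}
\|\sigma_j\|_{C^r},\qquad1/|v_j|,\qquad\|N_j\|_{C^r}/\|N_j(U_j)\|\qquad\text{are tight.}
\end{equation}

Thickness makes $U_j$ nearly uniform, even given some extra information. Let $Z$ be a finite-valued function of $x$, and let $H$ denote entropy. Given $Z$ and the vertical coordinate, the first $m$ horizontal binary digits of $x$ have entropy at least $m-H(Z)-o(m)$. The chain rule and Pinsker's inequality give, for each fixed dyadic interval $I$ of generation $q$,
\begin{equation}\label{unif}
\E\big|\Pp(U_j\in I\mid j,J_j,Z)-|I|\big|\le C\sqrt{qH(Z)/m}+o(1).
\end{equation}

We now pass to a limit. Put $t_j=n_{j+1}-n_j$ and $d_j=\lfloor2U_j\rfloor$, and move the origin of the index to the random level $j$. Along a subsequence, the variables converge in law to a stationary process indexed by $i\in\Z$, which we denote by the same letters. Curves converge in the $C^\infty$ topology. We record $N_i$ through $N_i/\|N_i\|_\infty$ and $\|N_i\|_\infty\in[1,\infty]$. In the limit, $\E t_0\le L$, $v_0\ne0$, and
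\[
U_{i+1}=2U_i-d_i,\qquad\sigma_{i+1}(s)=T^{t_i}\sigma_i\Big(\frac{d_i+s}2\Big),\qquad DT^{t_i}v_i=2v_{i+1}.
\]
Let $\F_0$ be generated by $\sigma_0$, or by $\sigma_0^+,\sigma_0^-,N_0$ in the two-sided case. By \eqref{unif}, $U_0$ is uniform and independent of $\F_0$. We write $r_i=t_{-1}+\dots+t_{-i}$.

\begin{lemma}\label{limit}
The law of $y_0$ is absolutely continuous with respect to $\mu$. Almost surely, $v_0\in E^u(y_0)$ and $\sigma_0(s)=\varphi_{v_0}(s-U_0)$.
\end{lemma}

\begin{proof}
The curve $T^{-r_i}\sigma_0$ is a piece of $\sigma_{-i}$ and has speed at most $2^{\Lambda-i}$. So $r_i\ge i/\Lambda-1$, and $r_i/i$ has a finite positive limit by the ergodic theorem. Hence the speed of $T^{-n}\sigma_0$ decays exponentially in $n$.

The finite measure $\nu=\E\sum_{0\le n<t_0}\delta_{T^ny_0}$ is invariant. It dominates the law of $y_0$ in the sense of null sets, because $y_0=y_i$ for the first $i\ge0$ with $t_i>0$. By Oseledets' theorem and the decay just noted, $y_0$ is regular, $v_0\in E^u(y_0)$, and $\sigma_0$ is a curve in $W^u(y_0)$.

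Suppose that, with positive probability, the forward orbit of $y_0$ is not equidistributed for $\mu$. Since $U_0$ is uniform given $\sigma_0$, some curve contains a positive-length set of such points, all regular and with stable manifolds transversal to the curve. These manifolds fill a set of positive area, contradicting ergodicity. So $y_0$ is almost surely generic for $\mu$, and $\nu$ is a multiple of $\mu$.

Finally, the smooth functions $h_i(s)=\varphi_{v_i}^{-1}\sigma_i(U_i+s)$ form a stationary sequence with $h_i(0)=0$, $h_i'(0)=1$ and $h_0(s)=2^ih_{-i}(2^{-i}s)$. Thus $\max|h_0''|\le2^{-i}\max|h_{-i}''|$, which tends to zero in probability. So $h_0(s)=s$.
\end{proof}

\subsection{The past and the future cannot match}

\begin{proposition}\label{key}
For every two-sided thick sequence, $\|N_j(U_j)\|\to\infty$ in probability.
\end{proposition}

\begin{proof}
Otherwise, by \eqref{tight}, there is a limit process for which $\M=\{\|N_0\|_\infty<\infty\}$ has positive probability. This event belongs to $\F_0$. It is shift invariant, because $N_{i+1}$ is obtained from $N_i$ by restricting to half of the interval and composing with $DT^{t_i^+}$ and $DT^{t_i^-}$. Lemma \ref{limit} applies to both sides: $\sigma_0^+$ is an affinely parametrized unstable arc, and $\sigma_0^-$ a stable one.

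\medskip\noindent\emph{Step 1. A measure of oscillation.} At a regular point define
\begin{equation}\label{kappa}
\kappa^+(u)=\sum_{n\ge0}a(u_n)\quad(u\in E^u),\qquad\kappa^-(u)=\sum_{n<0}a(u_n)\quad(u\in E^s).
\end{equation}
By \eqref{frame}, $u^*+\kappa^+(u)u$ spans $E^s$. Write $\Delta_hf(s)=f(s+h)-f(s)$. For nonzero $u$ in $E^u$ or $E^s$, put
\[
\Theta(u)=\sum_{n\in\Z}\Delta_1^3\big[a\circ\varphi_{u_n}'\big](0).
\]
We check convergence for $u\in E^u(y)$; the other case is symmetric. The part $n\ge0$ converges when $\varphi_u(0),\dots,\varphi_u(3)$ are regular.

For the part $n<0$, let $\rho(y)\le1$ be the largest length of a vector $w\in E^u(y)$ for which the first four derivatives of $\varphi_w$ are bounded by $1$ on $[-1,1]$. Then $\rho(Ty)\ge c\rho(y)$. The coboundary $\log\rho\circ T-\log\rho$ is bounded below, so it is integrable with mean zero, and $\log\rho(T^ny)=o(|n|)$ almost everywhere. For a unit vector $e\in E^u(y)$ and $|s|\le\rho(y)^2/2$, we have $|\varphi_e'(s)|\ge1/2$ and $|(a\circ\varphi_e')'''(s)|\le C\rho(y)^{-C}$. Now
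\[
a(\varphi_{u_n}'(s))=|u_n|^{-2}a\big(\varphi_{u_n/|u_n|}'(|u_n|s)\big).
\]
So its third derivative is $O(|u_n|2^{o(|n|)})$ as $n\to-\infty$, locally uniformly in $s$, and this is summable.

Thus, over almost every $y$, $\Theta(hu)$ is defined for almost every $h>0$. Clearly $\Theta(DTu)=\Theta(u)$. Moreover, almost surely, for almost all $(s,h)$ with $0\le s<s+3h\le1$,
\begin{equation}\label{theta}
h^2\,\Theta\big(h(\sigma_0^+)'(s)\big)=\Delta_h^3f(s),\qquad f=\kappa^+\circ(\sigma_0^+)'+S.
\end{equation}
Here $S$ is a $C^3$ function whose third derivative is the sum of the third derivatives of $a\circ(T^n\sigma_0^+)'$ over $n<0$.

\medskip\noindent\emph{Step 2. The oscillations cancel.} On $\M$, the map $N_i$ preserves $\omega$ and sends $(\sigma_i^-)'$ to $(\sigma_i^+)'$. So there is a smooth function $g_i$ on $[0,1]$ with
\[
N_i\big((\sigma_i^-)'\big)^*=\big((\sigma_i^+)'\big)^*-g_i\,(\sigma_i^+)'.
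\]
By \eqref{frame}, $4^{-i}g_i(U_i)$ equals $g_0(U_0)$ plus partial sums of the series $\kappa^+(v_0^+)$ and $\kappa^-(v_0^-)$, and these sums exhaust the series as $i\to\infty$. By stationarity, $4^{-i}g_i(U_i)\to0$ in probability. Since $U_0$ is uniform and independent of $\F_0$, we obtain on $\M$
\[
\kappa^+\circ(\sigma_0^+)'+\kappa^-\circ(\sigma_0^-)'=-g_0\quad\text{almost everywhere on }[0,1].
\]
Take this identity at index $-i$, and apply $4^ih^{-2}\Delta^3_{h2^{-i}}$ at the point $U_{-i}$. The four points involved lie in $[0,1]$ with probability tending to one. The right side is at most $h2^{-i}\|g_{-i}\|_{C^3}$ in modulus, so it tends to zero in probability. The first term on the left is the part $n\ge-r_i^+$ of the series $\Theta(hv_0^+)$, and the second is the part $n<r_i^-$ of $\Theta(hv_0^-)$. Hence, for each $h>0$,
\[
\Theta(hv_0^+)+\Theta(hv_0^-)=0\quad\text{almost surely on }\M.
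\]
Fix $\psi\in C_c^1(0,\infty)$ and put $F(u)=\pm\int\psi(h)\tanh\Theta(hu)\,dh/h$, with sign $+$ on $E^u$ and $-$ on $E^s$. Then $F\circ DT=F$ and $|F(\lambda u)-F(u)|\le C|\log\lambda|$ for $\lambda>0$. Choose a number $c_0$ that is an atom of neither $F(v_0^+)$ nor $F(v_0^-)$. We have shown that
\[
\zeta_i:=\one_\M\one_{\{F(v_i^+)>c_0\}}=\one_\M\one_{\{F(v_i^-)>c_0\}}.
\]

\medskip\noindent\emph{Step 3. The variable $\zeta_0$ is $\F_0$-measurable.} The sequence $(\zeta_i)$ can be read both from the future and from the past. We use mixing to show that it carries almost no entropy.

Call a finite-valued function of finitely many coordinates of the process \emph{robust} if it is almost surely continuous. A robust function can be evaluated at level $j$ before passing to the limit, and convergence in law is preserved. Every finite-valued measurable function agrees with a robust one outside an event of arbitrarily small probability.

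Fix a small $\eps>0$ and a robust $\hat\zeta$ with $\Pp(\hat\zeta\ne\zeta_0)\le\eps$. We will choose $\delta$ small in terms of $\eps$, and then an integer $q$ large in terms of both.

Write $v_0^\pm=\lambda^\pm e^\pm(y_0^\pm)$, where $e^\pm$ are measurable unit vector fields along $E^u$ and $E^s$. For $i\ge0$ we have $F(v_i^\pm)=F(2^{-i}\lambda^\pm e^\pm(y_0^\pm))$. Round $\lambda^\pm$ to a sufficiently fine finite set. By the Lipschitz property of $F$, stationarity and the choice of $c_0$, this changes each indicator $\one_{\{F(v_i^\pm)>c_0\}}$ with probability at most $\eps$, uniformly in $i$. Approximating, we obtain a robust label $A$, which records $\one_\M$ and the rounded $\lambda^\pm$, and $\{0,1\}$-valued functions $\Psi_i^\pm$ such that
\[
\Pp\big(\Psi_i^\pm(A,y_0^\pm)\ne\zeta_i\big)\le2\eps,\qquad0\le i<q.
\]
The number of values of $A$ does not depend on $q$. We may take each $\Psi_i^\pm(A,\cdot)$ constant on the pieces of a finite partition of $M$ with boundaries of zero area.

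Return to $G_m$. Cut the levels into \emph{runs} of length $q$, and group the runs into \emph{blocks} of about $\delta m$ levels. Let $Y$ list the values of $n_j^\pm$ and $A_j$ at the first level $j$ of every run. The times are nondecreasing and at most $Lm$, so counting the possible lists gives, for large $q$,
\[
H(Y)\le(m/q)(C_\eps+2\log q)+o(m)\le\eps\delta m.
\]
Partition $M$ into $O(\rho^{-2})$ cells of diameter at most $\rho=2^{-2\Lambda\sqrt\delta\,m}$, and mark a point in each. For a block starting at level $k$, let $W^\pm$ be the cell containing $y_k^\pm$. For a run of this block starting at $j$, let $\hat y^\pm$ be the image of the marked point of $W^\pm$ under $T^{\pm(n_j^\pm-n_k^\pm)}$, and set
\[
Z_{j+i}^\pm=\Psi_i^\pm(A_j,\hat y^\pm),\qquad0\le i<q.
\]
On blocks with $k\le6\Lambda^2\sqrt\delta\,m/\eta$, and on incomplete runs, set $Z^\pm=0$ instead.

In all but $2L/\sqrt\delta$ blocks, the times $n_j^\pm$ increase by at most $\sqrt\delta\,m$. In those blocks $\hat y^\pm$ is within $o(1)$ of $y_j^\pm$. The levels excluded so far form a fraction $O(\sqrt\delta)\le\eps$. Averaging over the $q$ possible positions of the runs, we find one position for which, for large $m$,
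\begin{equation}\label{error}
\Pp(Z_j^+\ne\hat\zeta_j)+\Pp(Z_j^-\ne\hat\zeta_j)\le10\eps.
\end{equation}

For a block with $k>6\Lambda^2\sqrt\delta\,m/\eta$ we have $\eta(n_k^++n_k^-)\ge6\log(1/\rho)$. Apply \eqref{sets} to two cells, sum over the $O(m^2)$ values of $n_k^\pm$, and divide by $\mu(G_m)$. This shows that each value of $(W^-,W^+)$ has probability at most $\rho^42^{o(m)}$. Since $H(W^\pm)\le2\log(1/\rho)+C$, the mutual information satisfies
\[
I(W^-;W^+)=o(m).
\]
The restriction $Z_B^\pm$ to a block $B$ is a function of $(Y,W^\pm)$. Therefore
\[
H(Z_B^+\mid Y)\le I(W^-;W^+\mid Y)+H(Z_B^+\mid Z_B^-)\le o(m)+H(Y)+H(Z_B^+\mid Z_B^-).
\]
Sum over the $O(1/\delta)$ blocks and use \eqref{error}. With $h_2$ the binary entropy function,
\[
H(Z^+)\le\big(C\eps+h_2(10\eps)\big)m+o(m).
\]

Let $\Phi$ be a continuous function of $(\sigma_0^\pm,N_0)$ with $|\Phi|\le1$, and $I$ a dyadic interval. Apply \eqref{unif} with $Z=Z^+$, use \eqref{error}, and pass to the limit:
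\[
\big|\E\big[\Phi\,\zeta_0\,(\one_I(U_0)-|I|)\big]\big|\le11\eps+C_I\sqrt{C\eps+h_2(10\eps)}.
\]
As $\eps$ is arbitrary, the left side vanishes. Since $\zeta_0$ is a function of $\F_0$ and $U_0$, it is $\F_0$-measurable.

\medskip\noindent\emph{Step 4. The stable direction is continuous along unstable manifolds.} Let $c_0$ and $\psi$ range over countable dense sets. By Step 3, almost surely on $\M$ and for almost every $h$, the function $s\mapsto\Theta(h(\sigma_0^+)'(s))$ is almost everywhere constant. By \eqref{theta}, $\Delta_h^4f(s)=0$ for almost all admissible $(s,h)$, that is,
\[
f(s)=4f(s+h)-6f(s+2h)+4f(s+3h)-f(s+4h).
\]
Regard the right side as a function of $h\in(0,h_0)$. It depends continuously on $s\in[0,1-4h_0]$ for convergence in measure, and it is constant for almost every $s$. It is therefore constant for every $s$, with a value continuous in $s$. So $f$, and with it $\kappa^+\circ(\sigma_0^+)'$, agrees almost everywhere with a continuous function on $[0,1)$.

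Thus $E^s$ agrees almost everywhere on the open arc $\sigma_0^+$ with a continuous line field. By stationarity and invariance, the same holds on the arcs $T^{r_i^+}\sigma_{-i}^+$. These are the images under $\varphi_{v_0^+}$ of $(-2^iU_{-i},2^i(1-U_{-i}))$, so they increase to $W^u(y_0^+)$. The set of $y$ such that $E^s$ has a continuous version $\bar E_y$ on $W^u(y)$ is invariant. It has positive area by Lemma \ref{limit}, hence full area. By absolute continuity, $\bar E_y(y)=E^s(y)$ almost everywhere.

\medskip\noindent\emph{Step 5. The contradiction.} By Lusin's theorem, choose a compact subset $\Omega$ of a Pesin block, of area close to one, on which $\bar E_z(z)=E^s(z)$ and the restriction of $\bar E_z$ to $W^u_{\rm loc}(z)$ depends continuously on $z$. By absolute continuity there is an invariant null set $\mathcal N$ outside which points are regular and $E^s=\bar E_z$ on $W^u_{\rm loc}(z)$, for all $z\in\Omega$.

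With positive probability, $\M$ holds and $y_0^\pm\in\Omega$. So we can fix a realization $(\sigma^+,\sigma^-,N)$ on $\M$, in the support of the limit law, and a compact set $B\subset(0,1)$ of positive length with $\sigma^\pm(B)\subset\Omega$. This realization is a smooth limit of triples $(\sigma^+_{(k)},\sigma^-_{(k)},N_{(k)})$ attached to actual horizontal segments. By Fubini's theorem we may take segments that meet $\mathcal N$ in zero length.

Slide $\sigma^+(B)$ onto $\sigma^+_{(k)}$ along local stable manifolds, and $\sigma^-(B)$ onto $\sigma^-_{(k)}$ along local unstable manifolds. In terms of parameters this gives maps $h_k^\pm:B\to[0,1]$ that tend uniformly to the identity, with Jacobians tending to one. The sets $h_k^\pm(B)$ lie in shrinking neighbourhoods of $B$ and have length tending to $|B|$. For large $k$ their intersection has positive length. Choose $s_k$ in it with $\sigma_{(k)}^\pm(s_k)\notin\mathcal N$. Along a subsequence, $s_k\to s\in B$.

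The point $\sigma_{(k)}^+(s_k)$ lies on the local stable manifold of a point of $\Omega$ tending to $\sigma^+(s)$, so its stable direction tends to $E^s(\sigma^+(s))$. The point $\sigma_{(k)}^-(s_k)$ lies on the local unstable manifold of a point of $\Omega$ tending to $\sigma^-(s)$. By continuity of $\bar E$, its stable direction tends to $E^s(\sigma^-(s))$, which is spanned by $(\sigma^-)'(s)$. Now $N_{(k)}(s_k)$ is the derivative of an iterate of $T$, so it maps the second of these stable directions to the first. In the limit,
\[
N(s)(\sigma^-)'(s)\in E^s(\sigma^+(s)).
\]
But this vector is $(\sigma^+)'(s)$, a nonzero unstable vector.
\end{proof}

\subsection{Induction on the duration of tangencies}

Let $\tau_*$ be the supremum of the $\tau$ for which $\mu(\Hh(m,\tau))$ decays exponentially. It is the same for $T$ and $T^{-1}$. Since $\Hh(m,\tau)$ is empty for $\tau<2/\Lambda$, we have $\tau_*\ge2/\Lambda$.

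Fix $\tau<\tau'<\tau_*$. The derivative of $T^n$ is $C^{|n|}$-Lipschitz. So for some $B$ and all large $k$, the $2^{-Bk}$-neighbourhood of $\Hh(k,\tau)$ lies in $\Hh(k-1,\tau')$, and has area at most $C2^{-ck}$.

Given a thick sequence and $x\in G_m$, call an interval of levels $[\ell-k,\ell]\subset[0,m]$ \emph{marked} if $T^{p_\ell}x\in\Hh(k,\tau)$.

\begin{lemma}\label{marked}
For every $\delta>0$ there is $k_0$ such that, for large $m$ and with probability at least $1-\delta$, every family of disjoint marked intervals of length at least $k_0$ has total length at most $\delta m$.
\end{lemma}

\begin{proof}
Put $e_l=p_{l+1}-p_l$ for $0\le l<m$, so that $\sum e_l\le Lm$. If $i\le i'$ and $p_l\le i'<p_{l+1}$, then $b(i)<l+1$ and $b(i')\ge l-\Lambda e_l$. Hence
\begin{equation}\label{drop}
\text{the drop on }[p_{\ell'},p_\ell]\text{ is at most }1+\Lambda\max_{\ell'\le l<\ell}e_l.
\end{equation}
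Let $\theta$ and $C_1$ be the constants of Lemma \ref{curve}, and $\theta'=\theta/(6\Lambda^2)$. Take large integers $A,R,C_0$, depending on $\delta$. Let $h_1\ge5\Lambda B/\theta$ be a positive multiple of $4$, and $h_{r+1}=\lceil A/\theta'\rceil h_r$. The number $k_0$ is chosen last. Call a level $j$ \emph{good} if $\|\sigma_j\|_{C^3}\le C_0$ and $|v_j|\ge1/C_0$.

Consider a family of total length greater than $\delta m$. We successively discard the intervals $[\ell-k,\ell]$ of four kinds.

(1) Those with $p_\ell-p_{\ell-l}>Al$ for some $k\le l\le\ell$. By the covering lemma for intervals, their total length is at most $2Lm/A$.

(2) Those for which more than a quarter of the levels in $(\ell-l,\ell]$ are not good, for some $k\le l\le\ell$. Their total length is at most eight times the number of levels that are not good. By \eqref{tight} and Markov's inequality, this is at most $\delta m/10$ with probability at least $1-\delta/2$, if $C_0$ is large.

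(3) Those with $\ell\le h_Rk$. The ones with $\ell\le\delta m/10$ have total length at most $\delta m/10$. Any other has $k\ge\delta m/(10h_R)$, and $T^nx\in\Hh(k,\tau)$ for some $n\le Lm$. This confines $x$ to a set of exponentially small area, whose probability tends to zero by thickness.

(4) Those for which, for each $r\le R$, some $l\in[\ell-h_rk,\ell)$ has $e_l>\theta'h_rk$. After (1), such an $l$ has $e_l\le Ah_rk\le\theta'h_{r+1}k$, so these $R$ values of $l$ are distinct. The interval lies within distance $e_l/\theta'$ of each of them. So the total length is at most $2Lm/(\theta'R)$.

For large $A$ and $R$, the remaining intervals have total length at least $\delta m/2$. Take one of them, and $h=h_r$ for which the condition in (4) fails. After (2), there is a good level $j\in(\ell-hk/2,\ell-hk/4]$. Put $n=p_\ell-n_j$. Since $j-\log C_0\le b(n_j)\le j+\Lambda$, for large $k_0$ we have $n_j\ge p_{\ell-hk}$ and
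\[
Bk/\theta\le hk/(5\Lambda)\le n\le Ah_Rk.
\]
By \eqref{drop}, the drop on $[n_j,p_\ell]$ is at most $\theta n$. Thus $U_j$ belongs to the set $X(\sigma_j,n,\Hh(k,\tau))$ of Lemma \ref{curve}.

Put $h_*=C_1Ah_R$. Let $Y(J_j,k)$ be the union of the dyadic intervals of generation $h_*k$ that meet one of these sets with $Bk/\theta\le n\le Ah_Rk$; let it be empty if $\|\sigma_j\|_{C^3}>C_0$. By Lemma \ref{curve}, its length is at most $2^{-c'k}$ for $k\ge k_0$, where $c'=\min(c,B)/2$.

The window $[j,j+h_*k]$ contains the marked interval. So we can extract disjoint windows, of total length at least $\delta m/4$, with $U_j\in Y(J_j,k)$ for each. Given $J_j$, this condition involves only the horizontal digits of $x$ in the window. Hence a prescribed family of windows is realized on a set of area at most $C2^{-c'\delta m/(4h_*)}$. The number of families of disjoint intervals of length at least $k_0$ in $[0,(h_*+1)m]$ grows at an exponential rate that tends to zero as $k_0\to\infty$. For large $k_0$ the union of these sets has exponentially small area, so its probability tends to zero.
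\end{proof}

Suppose now that $p_m\le n^+\le Lm$ on $G_m$, for an integer $n^+=n^+(m)$. Call a level $1\le\ell\le m$ \emph{$D$-revisited} if $b(n)\le\ell-D$ for some $n\in[p_\ell,n^+]$. Let $R_D$ be the number of such levels.

\begin{lemma}\label{time}
Let $\tau<\tau_*$ and $\delta>0$. If $D$ is large enough, then for large $m$, with probability at least $1-\delta$,
\[
n^+\ge\tau R_D+b(n^+)/\Lambda-\delta m.
\]
\end{lemma}

\begin{proof}
Take the lowest $D$-revisited level $\ell$. Let $q$ be the first time after $p_\ell$ with $b(q)\le\ell-D$, and $\ell'\le m$ the highest level with $p_{\ell'}\le q$. Repeat with the lowest $D$-revisited level above $\ell'$, and so on.

The time intervals $[p_\ell,q]$ so obtained are disjoint, and $b$ decreases by at least $D$ over each. So there are at most $\Lambda Lm/D$ of them. Since $b(0)\le0$, the time spent outside them is at least $b(n^+)/\Lambda$.

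The level intervals $[\ell,\ell']$ are disjoint and contain all revisited levels. Put $k=\ell'-\ell-\Lambda$. The vector $u_{p_{\ell'}}$ is at least $2^k$ times longer than both $u_{p_\ell}$ and $u_q$. So if $k\ge1$, either $q-p_\ell>\tau k$ or $[\ell'-k,\ell']$ is marked. Apply Lemma \ref{marked} with a small $\delta'$. With probability at least $1-\delta'$,
\[
\sum(q-p_\ell)\ge\tau\big(R_D-\delta'm-(k_0+\Lambda+1)\Lambda Lm/D\big).
\]
It remains to take $D$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tang}]
Suppose that $\tau_*<\infty$, and put $\tau=\tau_*-1/(2\Lambda)$. Then $\mu(\Hh(m',\tau+1/\Lambda))\ge2^{-o(m')}$ along a subsequence. At a polynomial cost in area, we fix the times $n^\pm$, and a square whose horizontal vector $u$ makes an angle at least $1/C$ with the contracted vector $w$. As $\omega(u,w)$ is preserved, $b(\pm n^\pm)\ge m$ for an integer $m=m'-C$. We have obtained a two-sided thick sequence with
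\begin{equation}\label{short}
n^++n^-\le(\tau+1/\Lambda)(m+C).
\end{equation}

Write $w$ as a multiple of $u^*+\kappa u$, and apply \eqref{frame} between time $0$ and each of the times $\pm n^\pm$. Eliminating $\kappa$ gives $|\sum_{-n^-\le i<n^+}a(u_i)|\le C4^{-m}$. Hence
\begin{equation}\label{gj}
4^j\Big|\sum_{-n_j^-\le i<n_j^+}a(u_i)\Big|\le C+C\sum_i4^{j-b(i)},
\end{equation}
where the last sum is over $[-n^-,-n_j^-]\cup[n_j^+,n^+]$.

Fix integers $l$ and $D$. Let $\mathcal E$ be the event that $j>l$, that $|v_j^\pm|\ge2^{-l}$, and that the level $j-l$ is $D$-revisited on neither side. On $\mathcal E$ we have $n_j^\pm\ge p_{j-l}^\pm$, so $b(i)>j-l-D$ in the last sum of \eqref{gj}. For each time $i$, the sum of $4^{j-b(i)}$ over $j<b(i)+l+D$ is at most $2\cdot4^{l+D}$. There are $O(m)$ times $i$, so the right side of \eqref{gj}, multiplied by $\one_{\mathcal E}$, has bounded expectation. By \eqref{frame}, so has $\one_{\mathcal E}\|N_j(U_j)\|$. Proposition \ref{key} now gives $\Pp(\mathcal E)\to0$.

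Let $l\to\infty$ and use \eqref{tight}. For every $D$, the fraction of levels that are $D$-revisited on neither side tends to zero in probability. In particular $R_D^++R_D^-\ge(1-\delta)m$ with probability tending to one. Adding the inequalities of Lemma \ref{time} for $T$ and $T^{-1}$, we get
\[
n^++n^-\ge\big(\tau(1-\delta)+2/\Lambda-2\delta\big)m.
\]
For small $\delta$ this contradicts \eqref{short}.
\end{proof}

\subsection{From tangencies to Pesin blocks}

For a regular point $x$, let $\beta(n)=\log\|DT^n|_{E^u(x)}\|$. Call a time interval $[i,i']$ \emph{slow} if $\beta(i')-\beta(i)<\chi(i'-i)$, and a \emph{$D$-fall} if $\beta(i')\le\beta(i)-D$.

\begin{lemma}\label{slow}
The area of the set where $[0,n]$ is slow decays exponentially in $n$.
\end{lemma}

\begin{proof}
By Lemma \ref{growth}, a slow interval of large length $l$ contains a $(\chi l/5)$-fall $[i,i']$. If $\beta(i-2l)\le\beta(i)-\chi l/5$, then $T^ix\in\Hh(\lfloor\chi l/5\rfloor,16/\chi)$. Otherwise $[i-2l,i]$ is slow, and we repeat the argument with it. Starting from $[0,n]$, the successive intervals have lengths $l=2^rn$ and lie in $[-2l,l]$. The procedure stops almost surely, because the Lyapunov exponent is at least $2\chi$. So the area is at most
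\[
\sum_{r\ge0}2^{r+2}n\;\mu\big(\Hh(\lfloor\chi2^rn/5\rfloor,16/\chi)\big),
\]
and Theorem \ref{tang} applies.
\end{proof}

\begin{lemma}\label{falls}
For every $\delta>0$ there is $D$ such that the set where the $D$-falls cover a length greater than $\delta n$ of $[0,n]$ has exponentially small area.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are $D_n\to\infty$ and sets of area $2^{-o(n)}$ on which the $D_n$-falls cover more than $\delta n$. Apply Lemma \ref{slow} to $T$ and $T^{-1}$, and remove at most half of each set. We may then assume, for some $n_0=o(n)$ tending to infinity, that over every interval of length $l\ge n_0$ meeting $[0,n]$, $E^u$ is expanded and $E^s$ is contracted by at least $2^{\chi l}$. In particular, the falls not contained in $[n_0,n]$ cover at most $3n_0$ of $[0,n]$.

Pass to a subset lying in one square, on which the horizontal vector $u$ makes an angle at least $1/C$ with $E^s$. In terms of unit vectors, $u=\alpha e^u+\alpha'e^s$ with $|\alpha|\ge1/C$ and $|\alpha'|\le C|\alpha|$. So
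\[
b(i)=\beta(i)+\log|\alpha|+o(1)\ge\chi i-C,\qquad n_0\le i\le n.
\]
Pass to a further subset on which $m=\lfloor\max_{[0,n]}b\rfloor$ is constant. We obtain a thick sequence, with $n^+=n$ and $m\le\Lambda n$. Since $\tau_*=\infty$, Lemma \ref{time} gives, for any $\tau$, a number $D$ and, for large $n$, a point of our set with $R_D\le2\Lambda n/\tau$.

For this point, consider all the $(2D+2)$-falls $[i,i']$ of the function $b$ within $[n_0,n]$. For large $n$ they include the $D_n$-falls of $\beta$ there. Every integer in $[b(i')+D,b(i)]$ is a $D$-revisited level, and the number of these integers is at least half the length of the range $[b(i'),b(i)]$. By the covering lemma, the union of the ranges has length at most $4R_D$.

Let $I$ be a component of this union, and $i_1,i_2$ the first and last times in $[n_0,n]$ at which $b\in I$. Between these times $b$ stays within $2D+2$ of $I$, since otherwise a fall starting at $i_1$ or ending at $i_2$ would enlarge $I$. So $b$ oscillates by at most $3|I|$ on $[i_1,i_2]$, and Lemma \ref{growth} gives $i_2-i_1\le C|I|$.

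Altogether, the $D_n$-falls cover at most $3n_0+Cn/\tau$ of $[0,n]$, with $C$ depending only on $T$. For large $\tau$ this is a contradiction.
\end{proof}

\subsection{End of the proof}\label{end}

\noindent\emph{(i)$\Rightarrow$(ii).} Given $\eps$, choose $\eps'\le1$ with $0<16\Lambda\eps'\le\min(\chi,\eps)$. For $D$ to be chosen, let $P$ be the set of regular points for which every $D$-fall $I$ satisfies $|I|\le\eps'\operatorname{dist}(0,I)$.

For $x\in P$, the drop of an unstable vector on $[n,n']$ is at most $D+\Lambda\eps'\max(|n|,|n'|)$. By Lemma \ref{growth}, both $\beta(n+k)-\beta(n)$ and $\beta(n)-\beta(n-k)$ are at least
\[
\tfrac74\chi k-4\Lambda\eps'|n|-C.
\]
By \eqref{kappa}, the sine of the angle between $E^s$ and $E^u$ at $T^nx$ is then at least $c2^{-8\Lambda\eps'|n|}$. Preservation of area gives $\|DT^k|_{E^s(T^nx)}\|\le C2^{-\chi k+12\Lambda\eps'|n|}$. So $P$ is a $(\chi,\eps)$-Pesin block.

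If $T^ix\notin P$, then $i$ is within distance $|I|/\eps'$ of a $D$-fall $I$. Falls are slow. By Lemma \ref{slow}, outside a set of exponentially small area, every fall responsible for a time $i\in[0,n]$ has length at most $\eps'n$, and so lies in $[-2n,3n]$. Choose $D$ by Lemma \ref{falls}. Outside another set of exponentially small area, these falls cover at most $5\delta n$. By the covering lemma, at most $C\delta n/\eps'$ times $i\in[0,n]$ then have $T^ix\notin P$. This is less than $n/2$ for small $\delta$.

\medskip\noindent\emph{(ii)$\Rightarrow$(iii).} By (ii), $\mu$ has nonzero exponents. Take the coding of Subsection \ref{coding}, the block $P$ for the corresponding $\eps$, and the finite set of symbols $F$ given by (b). Outside a set of exponentially small measure, a sequence has at least $n/2$ of its first $n$ symbols in $F$.

Fix a symbol $*$. By irreducibility and the bounded distortion implied by (a), there are $l$ and $c>0$ with the following property: given any word ending in $F$, the symbol $*$ appears within the next $l$ steps with conditional probability at least $c$. So the probability of seeing $n/2$ symbols of $F$ before the next $*$ is exponentially small. Hence the first return time to the cylinder $[*]$ has exponential tails.

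By (a), the first return tower over $[*]$ in the one-sided shift is a Young tower. Its natural extension is $(\Sigma,\hat\mu)$ up to a null set, and $\pi$ is Lipschitz when $\vartheta$ is close to one. This proves (iii).

\medskip\noindent\emph{(iii)$\Rightarrow$(i), and Theorem \ref{gauss}.} Let $p$ be the greatest common divisor of the return times. The $p$-th power of the tower map, restricted to the levels divisible by $p$, is an aperiodic Young tower with exponential tails. Its invariant probability projects to a $T^p$-invariant probability absolutely continuous with respect to $\mu$. This projection is $\mu$, since $\mu$ is mixing.

Young's theorem \cite{Y} gives exponential mixing for $T^p$, hence for $T$. By \cite[Theorems 3.1 and 3.4]{CG}, the natural extension of an aperiodic tower with exponential tails satisfies the inequality of Theorem \ref{gauss}. So does its Lipschitz factor $T^p$. Finally, grouping the variables $p$ at a time writes $K_T$ as $\tilde K_{T^p}$, with
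\[
\sum_i\lip_i(\tilde K)^2\le p4^{\Lambda p}\sum_j\lip_j(K)^2.
\]
This gives the inequality for $T$, and both theorems are proved. \qed

\appendix
\section{Appendix}

We prove the two estimates on iterated curves used above.

\begin{lemma}\label{yomdin}
For a thick sequence and every $r$, the variables $\|\sigma_j\|_{C^r}$ and $1/|v_j|$ are tight. In the two-sided case, so is $\|N_j\|_{C^r}/\|N_j(U_j)\|$.
\end{lemma}

\begin{proof}
We use an elementary sublevel estimate. Let $f\ne0$ be a smooth vector-valued function on $[0,1]$ with $\max|f^{(r)}|\le c_r\|f\|_{C^r}$, where $c_r$ is small. Then $\{|f|\le\rho\|f\|_{C^r}\}$ is covered by $C_r$ intervals of length $C_r\rho^{1/r}$. Indeed, by Taylor's formula, at each point some derivative of order less than $r$ of some coordinate is comparable to $\|f\|_{C^r}$. This persists on an interval of definite length. There Rolle's theorem bounds the number of components of the sublevel set of that coordinate, and finite differences bound their lengths. If $f$ is determined by $J_j$, then \eqref{unif} with constant $Z$ shows that $U_j$ avoids these intervals with probability close to one, for small $\rho$ and large $m$.

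Extend $T^{\pm1}$ and the matrix function $DT$ to $\R^d$, with bounded derivatives. Let $L_0\ge2$ bound the first derivatives of $T^{\pm1}$ and this matrix function. Write $|\gamma|_r=\max_{1\le k\le r}\max|\gamma^{(k)}|$. We choose $A$ large, then $r$ at least the given order with $2^r>2(4L_0)^A$, and then $\eps$ small. If $|\gamma|_r\le\eps$, then
\begin{equation}\label{chain}
|(T^{\pm1}\gamma)^{(k)}|\le L_0|\gamma^{(k)}|+C_r\eps^2,\qquad1\le k\le r.
\end{equation}

Let $\tilde n_j$ be the first $n\ge0$ with $|T^n\iota_j|_r\ge\eps$, and $\tilde\sigma_j=T^{\tilde n_j}\iota_j$. These depend only on $J_j$. The times are nondecreasing, with $\tilde n_0=0$ and $\tilde n_j\le n_j$. For large $j$ we have $\eps\le|\tilde\sigma_j|_r\le2L_0\eps$. Put $e_j=\tilde n_j-\tilde n_{j-1}$, summed over both sides in the two-sided case. Since $\sum e_j\le2Lm$, the maximal inequality shows that all but a fraction $C/A$ of the levels $j$ satisfy
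\begin{equation}\label{pliss}
e_i+\dots+e_j\le A(j-i+1),\qquad1\le i\le j.
\end{equation}
Restriction to half of the interval divides $r$-th derivatives by $2^r$. So \eqref{chain} gives
\[
\max|\tilde\sigma_j^{(r)}|\le L_0^{e_j}\big(2^{-r}\max|\tilde\sigma_{j-1}^{(r)}|+C_r\eps^2\big).
\]
Iterating and using \eqref{pliss}, we get $\max|\tilde\sigma_j^{(r)}|\le C_{r,A}\eps^2$ for large $j$. For small $\eps$, the sublevel estimate of order $r-1$ therefore applies to $\tilde\sigma_j'$.

So there is $q$ such that $|\tilde\sigma_j'(U_j)|\ge2^{-q}$ with probability at least $1-C/A$, for large $m$. The same inequality at level $j+q$ implies $n_j\le\tilde n_{j+q}$, and $\tilde n_{j+q}-\tilde n_j$ is tight by Markov's inequality. Thus, with probability at least $1-C/A$, the curve $\sigma_j$ is the image of $\tilde\sigma_j$ under a bounded iterate of $T$. As $A$ is arbitrary, the first two claims follow.

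Define $\tilde N_j$ like $N_j$, using the times $\tilde n_j^\pm$; the empty product is the identity. It is obtained from $\tilde N_{j-1}$ by restriction and by multiplication with $e_j$ factors $DT\circ\gamma$, where $|\gamma|_r\le2L_0\eps$. Each factor multiplies the $C^r$ norm by at most $L_0+C_r\eps\le2L_0$. So $z_j=\log\|\tilde N_j\|_{C^r}\ge0$ satisfies $z_j-z_{j-1}\le e_j\log(2L_0)$. Hence $\sum|z_j-z_{j-1}|\le Cm$, with $C$ independent of $r$ and $\eps$. We may thus require \eqref{pliss} with $e_k+|z_k-z_{k-1}|$ in place of $e_k$. Leibniz's rule gives
\[
\max\|\tilde N_j^{(r)}\|\le(2L_0)^{e_j}\big(2^{-r}\max\|\tilde N_{j-1}^{(r)}\|+C_r\eps2^{z_{j-1}}\big).
\]
Iterating, $\max\|\tilde N_j^{(r)}\|\le C_{r,A}\eps\|\tilde N_j\|_{C^r}$. The sublevel estimate bounds $\|\tilde N_j\|_{C^r}/\|\tilde N_j(U_j)\|$ with probability at least $1-C/A$. With the same kind of probability, $N_j$ differs from $\tilde N_j$ by boundedly many factors. This proves the last claim.
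\end{proof}

\begin{lemma}\label{curve}
Assume \eqref{em}. There are $\theta>0$ and an integer $C_1\ge1$ such that the following holds for every $C_0$, with a constant $C$ depending on $C_0$. Let $\sigma:[0,1]\to M$ be a smooth curve with $\|\sigma\|_{C^3}\le C_0$, let $n\ge1$, and let $A\subset M$. Let $X(\sigma,n,A)$ be the set of $s$ such that $|\sigma'(s)|\ge1/C_0$, the drop of $\sigma'(s)$ on $[0,n]$ is at most $\theta n$, and $T^n\sigma(s)\in A$. Then its $2^{-C_1n}$-neighbourhood $X'$ in $[0,1]$ satisfies
\[
|X'|\le C\big(\mu(A^\rho)+\rho\big),\qquad\rho=2^{-\theta n}.
\]
\end{lemma}

\begin{proof}
Take $\theta=\eta/22$. We may suppose $n$ large in terms of $C_0$. If $C_1$ is large, points $s\in X'$ have $|\sigma'(s)|\ge1/(2C_0)$, drop at most $\theta n+1$, and $T^n\sigma(s)\in A^{\rho/3}$. By cutting into boundedly many pieces, we may work in tubular coordinates $(s,y)$ around $\sigma$, with bounded $C^2$ norm. Put $u=\partial_s$. We thicken $\sigma(X')$ along the finite-time stable field
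\[
V=u^*+\Big(\sum_{0\le i<n}a(u_i)\Big)u.
\]

Consider a point where the drop of $u$ on $[0,n]$ is at most $D=\theta n+3$. For a tangent vector $w$,
\[
\nabla_wu_i=DT^i\nabla_wu+\sum_{k<i}DT^{i-k-1}D^2T(DT^kw,u_k).
\]
By \eqref{norm}, for $i\le n$,
\begin{equation}\label{der}
|\nabla_wu_i|\le Cn4^D|u_i|\sum_{0\le k\le i}|DT^kw|.
\end{equation}
For a unit vector $w$ and $k\le i$ we have $|DT^kw|\le Cn8^D|u_i|$. Also $|u_i|\ge c2^{-D}$. So the derivative of $a(u_i)$ along $w$ is at most
\[
C|u_i|^{-2}|DT^iw|+C|u_i|^{-3}|\nabla_wu_i|\le Cn^32^{6D},
\]
and $V$ and its first derivatives are bounded by $Cn^42^{6D}$. For $w=V$, formula \eqref{frame} gives the better bound $|DT^kV|\le Cn8^D$ for $k\le n$. By \eqref{der}, the derivative of each $b(i)$ along $V$ is at most $Cn^32^{5D}$.

Follow the flow of $V$ from $\sigma(X')$ for times in $[-r,r]$, where $r=\rho^7$. By these bounds, each $b(i)$ changes by less than one, so the drop remains at most $D$. Also, the image under $T^n$ moves by at most $\rho/3$. The derivative of $y$ along $V$ equals its derivative along $u^*$, so it has constant sign and size comparable to one. Hence the flow defines an injective map of $X'\times[-r,r]$ into a strip $|y|\le Cr$. Its Jacobian is at least $1/2$, because $\omega(u,V)=1$ and $rn^42^{6D}$ is small.

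Apply \eqref{sets}, with radius $r$, to this strip and to $A^{2\rho/3}$:
\[
r|X'|\le Cr\,\mu(A^\rho)+Cr^{-2}2^{-\eta n}.
\]
Since $r^{-3}2^{-\eta n}=\rho$, the lemma follows.
\end{proof}

\end{document}
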